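# Integral coalgebra models for all homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the space of $E_\infty$-coalgebra maps between the integral chains of nilpotent spaces, with no finiteness hypothesis. This removes the finite type assumption from Mandell's theorem that integral (co)chains determine the homotopy type. We deduce that nilpotent spaces embed fully faithfully in Frobenius-fixed coalgebras in spectra, and that all pointed connected spaces embed in Frobenius-fixed bialgebras. We also settle the conjecture of Rivera, Wierstra and Zeinalian on integral simplicial chains: it is true for torsion-free coalgebras, and false if torsion is allowed.

## 1. Introduction

We work with ∞-categories and write $\mathcal S$ for spaces. A *coalgebra* in a symmetric monoidal category $\mathcal D$ is an object of $\mathrm{coAlg}(\mathcal D)=\mathrm{CAlg}(\mathcal D^{op})^{op}$. For an $E_\infty$-ring $R$, the chains $R[X]=R\otimes\Sigma^\infty_+X$ form a coalgebra in $R$-modules. We write $\mathrm{Map}(R[X],R[Y])$ for the space of coalgebra maps.

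A *nilpotent* space is one whose components are all nilpotent. If $Y$ is connected and nilpotent, $Y_p$ is its $p$-completion and $\hat Y=\prod_pY_p$. The free loop space of $Y$ is $LY$.

### Previous results

**Integral results with finiteness.** Mandell [M2] proved that nilpotent spaces of finite type are equivalent if and only if their integral cochains are equivalent as $E_\infty$-algebras. He also showed that the cochain functor is faithful but not full. Yuan [Y], following a proposal of Nikolaus, embedded simply connected finite complexes fully faithfully in Frobenius-fixed $E_\infty$-rings. Horel [Ho] embedded nilpotent spaces of finite type in cosimplicial binomial rings.

**Results at one prime.** Bachmann and Burklund [BB] removed the finiteness hypothesis from Mandell's $p$-adic theorem [M1] by using coalgebras over $\bar{\mathbb F}_p$. Riedel [Ri] lifted their theorem to spherical Witt vectors.

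**Other kinds of coalgebra.** Simply connected spaces are modelled by coalgebras over the integral homology comonad [BH] and by Tate coalgebras [He]. Stelzer [St] embeds $H\mathbb Z$-local spaces in a homotopy category of strict flat simplicial coalgebras whose pure simple subcoalgebras are all $\mathbb Z$. These models use more rigid structure than an $E_\infty$-coalgebra, and they do not retain arbitrary fundamental groups.

**Arbitrary fundamental groups.** Rivera, Wierstra and Zeinalian [RWZ] conjectured that the simplicial coalgebra of integral chains, up to cobar quasi-isomorphism, determines every connected homotopy type. They proved this for spaces whose universal covers have finite type, and for zigzags of projective coalgebras.

### New results

**Theorem A.** *Let $X$ be any space and $Y$ any nilpotent space.*

1. *Base change $\mathrm{Map}(\mathbb S[X],\mathbb S[Y])\to\mathrm{Map}(\mathbb Z[X],\mathbb Z[Y])$ is an equivalence.*
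2. *The map $\mathrm{Map}(X,Y)\to\mathrm{Map}(\mathbb Z[X],\mathbb Z[Y])$ has a retraction $\rho$, natural in $X$ and $Y$. Every coalgebra map $f$ is chain homotopic to $\mathbb Z[\rho f]$.*
3. *If $Y$ is connected, there is a natural equivalence*
$$\mathrm{Map}(\mathbb Z[X],\mathbb Z[Y])\simeq \mathrm{Map}(X,\;Y\times_{\hat Y}L\hat Y),$$
*under which $\rho$ is projection to $Y$.*

**Corollary B.**

1. *Two nilpotent spaces are equivalent if and only if their integral chain coalgebras are equivalent. The same holds for diagrams of nilpotent spaces of any shape.*
2. *Two arbitrary pointed connected spaces $X,Y$ are equivalent if and only if $\mathbb Z[\Omega X]\simeq\mathbb Z[\Omega Y]$ as monoids in coalgebras.*

Nikolaus [N] recently made the coalgebraic Frobenius coherent. This defines a category $\mathrm{coAlg}^{\varphi=1}$ of connective coalgebras in spectra with a coherent trivialization of Frobenius at each prime (see §6).

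**Theorem C.**

1. *The functor $X\mapsto\mathbb S[X]$ from nilpotent spaces to $\mathrm{coAlg}^{\varphi=1}$ is fully faithful.*
2. *The functor $X\mapsto\mathbb S[\Omega X]$ from all pointed connected spaces to monoids in $\mathrm{coAlg}^{\varphi=1}$ is fully faithful.*

A $p$-adic version of (1) is proposed in [Ri]. Nikolaus [N] announces forthcoming work with Riedel on non-finite versions of Yuan's and Mandell's theorems, which may overlap with Theorems A and C. I know of no available proof, and I use only the Frobenius action from [N].

For the last result, a simplicial cocommutative coalgebra $C$ over $\mathbb Z$ is *connected* if $C_0=\mathbb Z$. A map of these is an *$\Omega$-quasi-isomorphism* if it induces a quasi-isomorphism on $\Omega NC$, the cobar construction of the normalized chains.

**Theorem D.**

1. *Reduced Kan complexes $X,Y$ are homotopy equivalent if and only if $\mathbb ZX$ and $\mathbb ZY$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of connected, degreewise torsion-free, simplicial cocommutative coalgebras.*
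2. *Torsion-freeness cannot be omitted. One connected simplicial cocommutative coalgebra receives $\Omega$-quasi-isomorphisms from $\mathbb ZX$ for uncountably many inequivalent $X$.*

The conjecture in [RWZ] is worded without a flatness condition, while their partial result assumes projectivity. Theorem D decides both readings.

### Method

The method comes from Hess and Shipley [HS, §5]. Limits of coalgebras are usually inaccessible. Their idea is to build coalgebras as Postnikov towers with cofree layers, and to control the pullbacks and the inverse limit by connectivity estimates on underlying objects.

We run this induction in each corner of an arithmetic square. The arithmetic square strategy is Mandell's [M2]. Without finite type, its difficult corner is "complete, then rationalize", which is no longer extension of scalars along a ring map. We show that the Postnikov induction still works in that corner (Lemma 2), and that Eilenberg–Mac Lane layers behave there as cofree coalgebras (Lemma 5). The Yoneda lemma then reduces the remaining coherence questions to computations on the circle.

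## 2. Points of coalgebras and Postnikov induction

Let $\mathcal D$ be symmetric monoidal. Give $\mathrm{Fun}(\mathcal D,\mathcal S)$ the Day convolution, enlarging the universe if $\mathcal D$ is large. Its commutative algebras are the lax symmetric monoidal functors. The Yoneda embedding $C\mapsto h^C=\mathrm{Map}_{\mathcal D}(C,-)$ of $\mathcal D^{op}$ is symmetric monoidal [HA, §§2.2.6, 4.8.1].

For a coalgebra $C$ and a lax symmetric monoidal functor $G:\mathcal D\to\mathcal S$, define
$$\mathrm{Pt}_G(C)=\mathrm{Map}_{\mathrm{CAlg}}(h^C,G).$$
Forgetting the algebra structures gives a natural map $u:\mathrm{Pt}_G(C)\to G(C)$. We use three formal properties.

- **(P1)** $\mathrm{Pt}_G(C)$ preserves limits in $G$, which are computed pointwise. It also preserves finite products in $C$, since products of coalgebras and coproducts of algebras are both tensor products.
- **(P2)** If $G=h^{\mathbf 1}$, then $\mathrm{Pt}_G(C)$ is the space of coalgebra maps $\mathbf 1\to C$.
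- **(P3)** If $H$ is a symmetric monoidal functor, then $\mathrm{Pt}_{G\circ H}(C)\simeq\mathrm{Pt}_G(HC)$. Indeed, left Kan extension along $H$ is symmetric monoidal and sends $h^C$ to $h^{HC}$.

The next lemma says that algebra maps are controlled by tensor powers. Variants are used in [Ri] and [N].

**Lemma 1.** *Let $\mathcal P$ be presentably symmetric monoidal, let $G\in\mathrm{CAlg}(\mathcal P)$, and let $(A_i\to A)_{i\in I}$ be a cocone in $\mathrm{CAlg}(\mathcal P)$. Suppose that*
$$\mathrm{Map}_{\mathcal P}(A^{\otimes n},G)\to\lim_i\mathrm{Map}_{\mathcal P}(A_i^{\otimes n},G)$$
*is an equivalence for every $n\ge0$. Then so is $\mathrm{Map}_{\mathrm{CAlg}}(A,G)\to\lim_i\mathrm{Map}_{\mathrm{CAlg}}(A_i,G)$.*

*Proof.* Let $\mathcal K$ be the closure under colimits of the functors $(-)^{\otimes n}:\mathrm{CAlg}(\mathcal P)\to\mathcal P$. Every $\Theta\in\mathcal K$ satisfies $\mathrm{Map}(\Theta A,G)\simeq\lim_i\mathrm{Map}(\Theta A_i,G)$.

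The class $\mathcal K$ is closed under pointwise tensor products, hence under applying $\mathrm{Sym}=\coprod_n(-)^{\otimes n}_{h\Sigma_n}$. So it contains every iterate $\mathrm{Sym}^{\circ q}$. The monadic bar resolution gives, naturally in $A$,
$$\mathrm{Map}_{\mathrm{CAlg}}(A,G)\simeq\mathrm{Tot}\,\mathrm{Map}_{\mathcal P}(\mathrm{Sym}^{\circ\bullet}A,G).$$
Now interchange the two limits. ∎

A *coefficient functor* is an exact, lax symmetric monoidal functor $E:\mathrm{Sp}\to\mathrm{Sp}$ that preserves connective spectra. Every space is a coalgebra in $\mathcal S$, so we may put
$$G_E(X)=\Omega^\infty E(\mathbb S[X]),\qquad T_E(X)=\mathrm{Pt}_{G_E}(X).$$
We need the following cases, where $(-)^\wedge=\prod_p(-)^\wedge_p$ and $\mathbb A=\mathbb Q\otimes\hat{\mathbb Z}$.

| $E(M)$ | Notation |
|---|---|
| $R\otimes M$, for $R$ a connective $E_\infty$-ring | $G_R,\ T_R$ |
| $M^\wedge_p$ | $G_p,\ T_p$ |
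| $(\mathbb Z\otimes M)^\wedge$ | $\hat G,\ \hat T$ |
| $\mathbb Q\otimes(\mathbb Z\otimes M)^\wedge$ | $G_{ad},\ T_{ad}$ |

Since $T_E(*)\simeq *$, functoriality gives a map $\eta:X\to T_EX$, natural in $X$ and $E$. The composite $u\eta$ is the Hurewicz map.

By (P2) and (P3), $T_RY=\mathrm{Map}(R,R[Y])$, compatibly with base change. Likewise $T_pY$ is the space of maps $\mathbb S^\wedge_p\to\mathbb S[Y]^\wedge_p$ of coalgebras in $p$-complete spectra. Colimits of coalgebras are computed on underlying objects, so
$$\mathrm{Map}(R[X],R[Y])\simeq\mathrm{Map}(X,T_RY).\tag{1}$$
Here $R[g]$ corresponds to $\eta g$, and passing to the underlying module map corresponds to composing with $u$.

**Lemma 2.** *Let $E$ be a coefficient functor.*

(a) *If $X\to X'$ induces equivalences $G_E(X^n)\to G_E(X'^n)$ for all $n$, then $T_EX\simeq T_EX'$.*

(b) *If $X$ maps to a tower $(X_s)$ and the connectivity of $X\to X_s$ tends to infinity, then $T_EX\simeq\lim_s T_EX_s$.*

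(c) *Let $F$ be the fiber of $X\to B$ over $b$, where $B$ is simply connected or discrete. Then $T_EF$ is the fiber of $T_EX\to T_EB$ over $\eta(b)$.*

*Proof.* Parts (a) and (b) follow from Lemma 1. For (b), note that $E$ preserves the connectivity of maps.

For (c), consider the cosimplicial cobar construction $X\times B^\bullet\times\{b\}$, coaugmented by $F$. Since $T_E$ preserves finite products, it carries this to the cobar construction of $T_EX\to T_EB\leftarrow *$, whose totalization is the fiber. The $n$-th power of our cobar construction is the cobar construction of $X^n\to B^n\leftarrow *$. By Lemma 1 it therefore suffices to prove, for all $X\to B$ as in the statement, that
$$E(\mathbb S[F])\simeq\mathrm{Tot}\,E(\mathbb S[X\times B^\bullet\times\{b\}]).\tag{2}$$

If $B$ is discrete, the coaugmented cosimplicial spectrum $\mathbb S[F]\to\mathbb S[X\times B^\bullet\times\{b\}]$ is a direct summand of $\mathbb S[X]\to\mathbb S[X\times B^\bullet\times B]$. The latter is split, so (2) holds.

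Suppose $B$ is simply connected. The Eilenberg–Moore theorem in homology [EM], which needs no finiteness, gives (2) for $E=\mathbb Z\otimes-$. The $s$-th layer of that Tot tower is
$$\Sigma^{-s}\,\mathbb Z[X]\otimes\tilde{\mathbb Z}[B]^{\otimes s},$$
which is $s$-connective. Hence the fiber of $\mathbb Z[F]\to\mathrm{Tot}_s$ is $s$-connective.

Exact functors commute with $\mathrm{Tot}_s$. The fiber of $\mathbb S[F]\to\mathrm{Tot}_s\,\mathbb S[X\times B^\bullet\times\{b\}]$ is bounded below, so it is $s$-connective by the Hurewicz theorem. It remains so after applying $E$. Letting $s\to\infty$ gives (2). ∎

**Lemma 3.** *The functors $T_{\mathbb S}$, $T_{\mathbb Z}$ and $T_p$ preserve arbitrary disjoint unions.*

*Proof.* Let $T$ be one of these functors. It maps to $T_{\mathbb F_p}$ for some $p$. For a set $S$, the space $T_{\mathbb F_p}S$ is the set of grouplike elements of the ordinary coalgebra $\mathbb F_p[S]$, which is $S$.

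We also have $T\{0,1\}=\{0,1\}$. Indeed, by duality this is the space of algebra maps $\mathbf 1\times\mathbf 1\to\mathbf 1$, which is the set of idempotents of $\pi_0\mathbf 1$.

Let $Y=\coprod_{s\in S}Y_s$. The fiber of $TY\to T_{\mathbb F_p}S=S$ over $s$ equals the fiber over $1$ of the map $TY\to T\{0,1\}$ induced by the indicator function of $Y_s$. By Lemma 2(c), this fiber is $TY_s$. ∎

## 3. One prime at a time

Let $\mathcal N\subset\mathcal S$ be the full subcategory of connected nilpotent spaces. We use the following classical facts [MP].

- For $X\in\mathcal N$, the spaces $X_p$ and $\hat X$ lie in $\mathcal N$. They are the localizations of $X$ at $H\mathbb F_p$ and $\bigoplus_pH\mathbb F_p$ respectively.
- The Postnikov tower of $X\in\mathcal N$ has a principal refinement.
- An integral homology equivalence between nilpotent spaces is an equivalence.

We also use two theorems on coalgebras.

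**Bachmann–Burklund** [BB, Theorem 1.2]. *The functor $\bar{\mathbb F}_p[-]$ is fully faithful on $p$-complete nilpotent spaces.* In particular $\eta:Y\to T_{\bar{\mathbb F}_p}Y$ is an equivalence for such $Y$.

**Riedel** [Ri, Theorems A and C, applied to maps out of the unit coalgebra]. *For connected $X$, the base change maps*
$$T_pX\to T_{\mathbb F_p}X\qquad\text{and}\qquad T_{\mathbb F_p}X\to T_{\mathbb F_p\oplus\Sigma\mathbb F_p}X$$
*are equivalences.* Here $\mathbb F_p\oplus\Sigma\mathbb F_p$ is the split square-zero extension.

**Proposition 4.** *For $X\in\mathcal N$ there are natural equivalences*

(a) $T_{\bar{\mathbb F}_p}X\simeq X_p$ *and* $T_pX\simeq T_{\mathbb F_p}X\simeq LX_p$;

(b) $\hat TX\simeq\prod_pT_{\mathbb F_p}X\simeq L\hat X$;

(c) $T_{\mathbb S}X\simeq T_{\mathbb Z}X$.

*Proof.* (a) We use Galois descent, as in [M1]. Lemma 2(a) and [BB] give equivalences
$$T_{\bar{\mathbb F}_p}X\longrightarrow T_{\bar{\mathbb F}_p}X_p\xleftarrow{\ \eta\ }X_p.$$
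Let $\mathbb Z$ act on $\bar{\mathbb F}_p$ by Frobenius. By naturality in the coefficients, these maps are equivariant for the trivial action on $X_p$. The Artin–Schreier sequence gives $\mathbb F_p=\bar{\mathbb F}_p^{\,h\mathbb Z}$. This is a finite limit, so it commutes with tensor products. By (P1), $T_{\mathbb F_p}X\simeq X_p^{h\mathbb Z}=LX_p$. The remaining equivalence is Riedel's.

(b) As a square-zero extension [HA, §7.4.1], $\mathbb Z/p^{j+1}$ is a pullback of $E_\infty$-rings
$$\mathbb Z/p^j\times_{\mathbb F_p\oplus\Sigma\mathbb F_p}\mathbb F_p.$$
By (P1) and Riedel's theorem, $T_{\mathbb Z/p^{j+1}}X\simeq T_{\mathbb Z/p^j}X$. Now apply (P1) to $\hat G=\prod_p\lim_jG_{\mathbb Z/p^j}$.

(c) The fiber of $\mathbb S[W]\to\mathbb Z[W]$, for any space $W$, is $\tau_{\ge1}\mathbb S\otimes\mathbb S[W]$. The positive stable stems are finite, so each homotopy group of this fiber has bounded exponent. The fiber is therefore complete, and $G_{\mathbb S}=G_{\mathbb Z}\times_{\hat G}\prod_pG_p$. The claim follows from (P1), (a) and (b). ∎

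## 4. Cofree layers and the arithmetic square

**Lemma 5.** *Let $\Lambda$ be a free abelian group of any rank, let $n\ge1$, and put $K=K(\Lambda,n)$. The map $u$, followed by the fundamental class $\iota:\mathbb Z[K]\to\Sigma^n\Lambda$, gives equivalences*
$$T_{\mathbb Q}K\simeq K(\mathbb Q\otimes\Lambda,n),\qquad T_{ad}K\simeq K(\mathbb Q\otimes\hat\Lambda,n).$$

*Proof.* Let $J$ be the functor $\mathbb Q\otimes-$ or $\mathbb Q\otimes(-)^\wedge$ on the derived category of $\mathbb Z$, and put $V=\Sigma^n\Lambda$. By (P3), the map in question is obtained by applying $\mathrm{Map}_{\mathrm{CAlg}}(-,\Omega^\infty J)$ to the algebra map $\mathrm{Sym}(h^V)\to h^{\mathbb Z[K]}$ determined by $\iota$.

By Lemma 1, with $I$ a point, it suffices to show for each $m\ge0$ that
$$J(\mathbb Z[K^m])\longrightarrow\prod_{a\in\mathbb N^m}J(V^{\otimes|a|})^{h\Sigma_a}\tag{3}$$
is an equivalence. Here $|a|=\sum a_j$ and $\Sigma_a=\prod\Sigma_{a_j}$. The $a$-component applies the $a_j$-fold diagonal to the $j$-th factor and then applies $\iota$ to every factor.

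Before applying $J$, these components define a map of graded abelian groups
$$\delta:H_*(K^m;\mathbb Z)\longrightarrow W:=\bigoplus_a(V^{\otimes|a|})^{\Sigma_a},$$
where the invariants are taken with Koszul signs.

*Claim: in each degree $i$, the kernel and cokernel of $\delta$ have bounded exponent.*

If $\Lambda$ has finite rank, both sides are finitely generated in each degree. The dual of $\delta\otimes\mathbb Q$ is the usual isomorphism from the free graded commutative algebra on the fundamental classes to $H^*(K^m;\mathbb Q)$. So the kernel and cokernel are finite.

In general, choose a basis of $\Lambda$. Both sides are functors of $\Lambda$ preserving filtered colimits, and $\delta$ is natural. The coordinate projections split $\delta$ as a direct sum of cross-effects $\delta_U$, indexed by the finite subsets $U$ of the basis. The source of $\delta_U$ is the reduced homology of the smash product of $|U|$ copies of $K(\mathbb Z,n)^m$. Its target consists of the invariant combinations of monomials involving exactly the basis vectors in $U$. Both vanish in degree $i$ if $n|U|>i$.

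Thus, in degree $i$, every nonzero summand already occurs for $\Lambda=\mathbb Z^i$. The claim follows from the finite rank case.

For an abelian group $A$ put $J_k(A)=\pi_kJ(A)$. These are additive functors to rational vector spaces. They therefore invert homomorphisms whose kernel and cokernel have bounded exponent. By transfer, they also commute with invariants under finite groups. The functor $J_1$ vanishes on torsion-free groups, and there are natural exact sequences
$$0\to J_0(H_iM)\to\pi_iJ(M)\to J_1(H_{i-1}M)\to0.$$
Since $W$ is torsion-free, the claim gives $J_1H_*(K^m)=0$ and
$$\pi_iJ(\mathbb Z[K^m])\cong J_0(W_i)\cong\bigoplus_{n|a|=i}\big(\pi_iJ(V^{\otimes|a|})\big)^{\Sigma_a}.$$
The last sum is finite. It is $\pi_i$ of the target of (3), because $J(V^{\otimes|a|})$ is rational and concentrated in degree $n|a|$. So (3) is an equivalence. ∎

The inclusion $\mathcal N\to\mathcal S$ is corepresented by the point. The Yoneda lemma therefore gives the following principle.

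**(U)** *If $\Psi:\mathcal N\to\mathcal S$ satisfies $\Psi(*)\simeq *$, there is an essentially unique natural map $X\to\Psi(X)$.*

Let $c:\hat X\to L\hat X$ be the inclusion of constant loops. Using the composite $\hat X\xrightarrow{c}L\hat X\simeq\hat TX\to T_{ad}X$, define
$$M(X)=T_{\mathbb Q}X\times_{T_{ad}X}\hat X.$$
By (U) there is a natural map $X\to M(X)$, and its components are $\eta$ and the completion map.

**Proposition 6.** *The map $X\to M(X)$ is an equivalence for every $X\in\mathcal N$.*

*Proof.* First take $K=K(\Lambda,n)$ with $\Lambda$ free. Under Lemma 5, the map $\hat K\to T_{ad}K$ factors as
$$\hat K\to\hat TK\xrightarrow{\ \iota u\ }K(\hat\Lambda,n)\to K(\mathbb Q\otimes\hat\Lambda,n).$$
By (U), the composite $K\to\hat K\to\hat TK$ is $\eta$. So $\hat K\to K(\hat\Lambda,n)$ restricts on $K$ to the completion map, and is therefore an equivalence. The exact sequence
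$$0\to\Lambda\to(\mathbb Q\otimes\Lambda)\oplus\hat\Lambda\to\mathbb Q\otimes\hat\Lambda\to0$$
now shows that $K\simeq M(K)$.

Lemma 2 applies to $T_{\mathbb Q}$, to $T_{ad}$, and to each factor of $\hat X\simeq\prod_pT_{\bar{\mathbb F}_p}X$. Hence $M$ preserves fiber sequences in $\mathcal N$ with simply connected base, and limits of towers as in Lemma 2(b).

Any abelian group $A$ has a free resolution $0\to\Lambda_1\to\Lambda_0\to A\to0$. Then $K(A,n)$ is the fiber of $K(\Lambda_1,n+1)\to K(\Lambda_0,n+1)$. So the proposition holds for all $K(A,n)$ with $n\ge1$.

Finally, any $X\in\mathcal N$ is the limit of a tower with $X_0=*$, in which $X_{s+1}$ is the fiber of a map $X_s\to K(A_s,n_s)$, with $n_s\ge2$ and $n_s\to\infty$. Induct on $s$ and pass to the limit. ∎

## 5. Proofs of Theorem A and Corollary B

**Proposition 7.** *For $X\in\mathcal N$ there is a natural cartesian square*
$$\begin{array}{ccc}T_{\mathbb Z}X&\longrightarrow&\hat TX\simeq L\hat X\\ {\scriptstyle r}\downarrow&&\downarrow{\scriptstyle \mathrm{ev}}\\ X&\longrightarrow&\hat X,\end{array}$$
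*whose top map is change of coefficients. There are natural homotopies $r\eta\simeq\mathrm{id}$ and $u\simeq u\eta r$.*

*Proof.* The arithmetic square for chain complexes gives $G_{\mathbb Z}=G_{\mathbb Q}\times_{G_{ad}}\hat G$. By (P1),
$$T_{\mathbb Z}=T_{\mathbb Q}\times_{T_{ad}}\hat T.$$
Put $P=T_{ad}\times_{G_{ad}}\hat G$. Change of coefficients and $u$ give a natural map
$$\psi:L\hat X\simeq\hat TX\to P(X).$$

*We claim that $\psi$ is naturally homotopic to $\psi\circ c\circ\mathrm{ev}$.*

Both $X\mapsto L\hat X$ and $P$ invert the completion maps $X\to\hat X$; for $P$ this uses Lemma 2(a). Natural transformations between them may therefore be computed on the complete objects of $\mathcal N$. On those objects, $L$ is corepresented by the completion of $S^1$. By the Yoneda lemma, the space of such transformations is $P(\widehat{S^1})\simeq P(S^1)$.

Now
$$\hat G(S^1)=\hat{\mathbb Z}\times K(\hat{\mathbb Z},1),\qquad G_{ad}(S^1)=\mathbb A\times K(\mathbb A,1).$$
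By Lemma 5, $u$ identifies $T_{ad}(S^1)$ with one component of $G_{ad}(S^1)$. This is the component $\{1\}\times K(\mathbb A,1)$, since it contains $u\eta(*)$. Hence $P(S^1)\simeq K(\hat{\mathbb Z},1)$. This space is connected, which proves the claim.

Fix a natural homotopy as in the claim. It factors $\psi$ as
$$L\hat X\xrightarrow{\mathrm{ev}}\hat X\xrightarrow{\psi c}P(X).$$
Pull this factorization back along $T_{\mathbb Q}X\to T_{ad}X$. We obtain
$$T_{\mathbb Z}X\to M(X)\to T_{\mathbb Q}X\times_{T_{ad}X}P(X),\tag{4}$$
where the first map is a base change of $\mathrm{ev}$. By Proposition 6, this gives $r$ and the cartesian square. Principle (U) gives $r\eta\simeq\mathrm{id}$.

The map $u:T_{\mathbb Z}X\to G_{\mathbb Z}X$ is the composite of (4) with the evident map to $G_{\mathbb Q}X\times_{G_{ad}X}\hat GX$. Thus $u\simeq vr$ for a natural map $v$. Then $v\simeq vr\eta\simeq u\eta$. ∎

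*Proof of Theorem A.* Part (1) follows from equation (1), Proposition 4(c) and Lemma 3. Part (3) follows from equation (1) and Proposition 7.

By Lemma 3, the functor $T_{\mathbb Z}$ on nilpotent spaces is left Kan extended from $\mathcal N$. So $r$ and the two homotopies of Proposition 7 extend to all nilpotent spaces. If $f$ corresponds to $f^\flat:X\to T_{\mathbb Z}Y$, put $\rho f=rf^\flat$. This is a natural retraction because $r\eta\simeq\mathrm{id}$. The chain maps underlying $f$ and $\mathbb Z[\rho f]$ correspond to $uf^\flat$ and $u\eta rf^\flat$, which are homotopic. ∎

*Proof of Corollary B.* The "only if" directions are clear. Let $X,Y$ be diagrams of nilpotent spaces, and let $f:\mathbb Z[X]\to\mathbb Z[Y]$ be an equivalence of diagrams of coalgebras. The composite
$$X\xrightarrow{\eta}T_{\mathbb Z}X\xrightarrow{f_*}T_{\mathbb Z}Y\xrightarrow{r}Y$$
is a map of diagrams. By Theorem A(2), it is objectwise a homology equivalence, hence an equivalence. This proves (1).

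A monoid is a simplicial object satisfying the Segal conditions, and loop spaces are nilpotent. So (1) turns an equivalence of monoids $\mathbb Z[\Omega X]\simeq\mathbb Z[\Omega Y]$ into an equivalence of monoids $\Omega X\simeq\Omega Y$. Taking classifying spaces proves (2). ∎

## 6. Frobenius-fixed coalgebras

For a bounded below coalgebra $C$ in $p$-complete spectra, the coalgebraic Frobenius is
$$\varphi_C:C\to(C^{\otimes p})^{hC_p}\to(C^{\otimes p})^{tC_p}\xleftarrow{\ \simeq\ }C.\tag{5}$$
The first map is the iterated comultiplication and the last is the Tate diagonal.

**Nikolaus** [N, Theorem 1.3]. *There is an action of the monoidal category $B\mathbb N$ on bounded below $p$-complete coalgebras. Its unique object acts as the identity functor, and $1\in\mathbb N$ acts as $\varphi$.*

Let $\mathcal C_p$ be the full subcategory of connective $p$-complete coalgebras on which $\varphi$ is invertible. On $\mathcal C_p$ the action extends to an action of $S^1=B\mathbb Z$. By naturality of $\varphi$, the category $\mathcal C_p$ is closed under colimits and finite products. The forgetful functor $\mathcal C_p^{hS^1}\to\mathcal C_p$ creates these.

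There is therefore a unique colimit-preserving functor $\mathcal S\to\mathcal C_p^{hS^1}$ sending the point to the terminal object $\mathbf 1$. It lifts $X\mapsto\mathbb S[X]^\wedge_p$. Dualizing the definition in [Y], put
$$\mathrm{coAlg}^{\varphi=1}=\mathrm{coAlg}(\mathrm{Sp}_{\ge0})\times_{\prod_p\mathrm{coAlg}(\mathrm{Sp}^\wedge_p)}\prod_p\mathcal C_p^{hS^1}.$$
We obtain a functor $\mathbb S[-]:\mathcal S\to\mathrm{coAlg}^{\varphi=1}$ that preserves finite products.

The space $T_pY=\mathrm{Map}_{\mathcal C_p}(\mathbf 1,\mathbb S[Y]^\wedge_p)$ now carries an $S^1$-action, natural in $Y$. Its homotopy fixed points form the corresponding mapping space in $\mathcal C_p^{hS^1}$. We test this action on a Galois extension of the $p$-complete sphere; such extensions also underlie the argument in [Y].

**Lemma 8.** *Some orbit $S^1\to T_p(BC_p)$ is not nullhomotopic.*

*Proof.* Put $C=\mathbb S[BC_p]^\wedge_p=\mathbf 1_{hC_p}$ and $q=p^p$.

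*Step 1: a coalgebra with nontrivial Frobenius.* Let $A$ be the dual of the finite étale $\mathbb S^\wedge_p$-algebra with residue field $\mathbb F_q$. By étale rigidity [HA, §7.5], the endomorphism space of $A$ is the discrete group $\mathrm{Gal}(\mathbb F_q/\mathbb F_p)=C_p$. In particular $A\in\mathcal C_p$.

We compute $\varphi_A$ on $V=\pi_0A/p=\mathrm{Hom}(\mathbb F_q,\mathbb F_p)$. On $\pi_0$, the Tate diagonal sends an element to the class of its $p$-th tensor power. So (5) says that $\varphi_A(v)^{\otimes p}$ and the $p$-fold comultiplication of $v$ agree in $\hat H^0(C_p;V^{\otimes p})$. Evaluation on $a^{\otimes p}$, for $a\in\mathbb F_q$, kills norms. It gives $\varphi_A(v)(a)=v(a^p)$. Thus $\varphi_A$ is a generator $\sigma$ of $C_p$.

Let $\epsilon:A\to\mathbf 1$ be the counit. By the normal basis theorem, $V$ is free of rank one over $\mathbb F_p[C_p]$. So $A_{hC_p}\to\mathbf 1$ is a mod $p$ homology equivalence, hence an equivalence. We obtain two points of $C$: the base point $e$, and
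$$x:\mathbf 1\simeq A_{hC_p}\xrightarrow{\ \epsilon_{hC_p}\ }\mathbf 1_{hC_p}=C.$$

*Step 2: an identity of paths.* We compute in the fundamental groupoids of mapping spaces. Since $\mathbf 1$ is terminal, there is a unique path $\kappa:\epsilon\sigma\Rightarrow\epsilon$.

For any object $Z$ with $C_p$-action, the projection $\pi_Z:Z\to Z_{hC_p}$ comes with a path $\pi_Z\sigma\Rightarrow\pi_Z$, natural in $Z$. For $Z=A$ this path is $\kappa$. For $Z=\mathbf 1$ it is the loop $\gamma$ at $e$ given by a generator of $\pi_1BC_p$. Naturality for $\epsilon$ provides a path $h:x\epsilon\Rightarrow e\epsilon$ with
$$h\circ(x\kappa)=(\gamma\epsilon)\circ(e\kappa)\circ(h\sigma).\tag{6}$$
The loop $\gamma\epsilon$ is nontrivial. Indeed, the associated map of spectra $\Sigma A\to C$ induces the surjection $V\xrightarrow{\epsilon}\mathbb F_p=H_1(BC_p;\mathbb F_p)$.

*Step 3: comparison with the circle action.* The fixed point structure on $C$ includes a path $\varphi_C\Rightarrow\mathrm{id}$. Together with naturality of $\varphi$, it gives for each $f:Z\to C$ a path
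$$\beta_f:f\varphi_Z\Rightarrow\varphi_Cf\Rightarrow f.$$
These paths are natural in $f$ and compatible with precomposition. For $z:\mathbf 1\to C$, the orbit through $z$ is, up to orientation, the loop obtained from $\beta_z$ using the unique identification $\varphi_{\mathbf 1}\simeq\mathrm{id}$.

Suppose the orbits through $x$ and $e$ are both nullhomotopic. Then $\beta_{x\epsilon}=x\kappa$ and $\beta_{e\epsilon}=e\kappa$. Naturality of $\beta$ along $h$ gives
$$h\circ(x\kappa)=(e\kappa)\circ(h\sigma).$$
This contradicts (6), because $\gamma\epsilon$ is nontrivial. ∎

**Proposition 9.** *For $Y\in\mathcal N$, the map $(T_pY)^{hS^1}\to T_pY$ is naturally equivalent to the inclusion of constant loops $Y_p\to LY_p$.*

*Proof.* Both sides invert $Y\to Y_p$, so we may restrict to $p$-complete $Y$. By Proposition 4(a), $T_p$ is then corepresented by $K=K(\mathbb Z_p,1)$. By the Yoneda lemma, the natural $S^1$-action on $T_p$ comes from an action on $K$. Thus
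$$(T_pY)^{hS^1}\simeq\mathrm{Map}(K_{hS^1},Y).$$

Let $d\in\pi_1K=\mathbb Z_p$ be the class of an orbit $S^1\to K$. For any $f:K\to BC_p$, evaluation at a point embeds $\pi_1(\mathrm{Map}(K,BC_p),f)$ in $C_p$. It sends the orbit through $f$ to $\pm f_*(d)$. If $p$ divided $d$, all these orbits would be nullhomotopic, contrary to Lemma 8. So $d$ is a unit.

The orbit map $S^1\to K$ is therefore an equivariant mod $p$ homology equivalence. Hence $K_{hS^1}$ has the mod $p$ homology of a point. Since $Y$ is $p$-complete, the inclusion of constant maps $Y\to\mathrm{Map}(K_{hS^1},Y)$ is an equivalence. ∎

*Proof of Theorem C.* The mapping space from $\mathbb S[X]$ to $\mathbb S[Y]$ in $\mathrm{coAlg}^{\varphi=1}$ takes colimits in $X$ to limits. So for (1) we may take $X=*$. We must show that
$$Y\longrightarrow\Psi(Y):=T_{\mathbb S}Y\times_{\prod_pT_pY}\prod_p(T_pY)^{hS^1}$$
is an equivalence.

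For connected $Y$, Propositions 4, 7 and 9 give natural equivalences
$$\Psi(Y)\simeq(Y\times_{\hat Y}L\hat Y)\times_{L\hat Y}\hat Y\simeq Y.$$
By (U), the map $Y\to\Psi(Y)$ is inverse to their composite.

In general, write $Y=\coprod Y_s$ with each $Y_s$ connected. By Lemma 3, $T_{\mathbb S}Y=\coprod T_{\mathbb S}Y_s$, and $T_pY_s$ is a union of components of $T_pY$. So the part of $\Psi(Y)$ over $T_{\mathbb S}Y_s$ is $\Psi(Y_s)$. This proves (1).

A fully faithful functor preserving finite products is fully faithful on monoids. Loop spaces are nilpotent, and $\Omega$ is fully faithful from pointed connected spaces to monoids in spaces. This proves (2). ∎

## 7. The Rivera–Wierstra–Zeinalian conjecture

In this section simplicial coalgebras are strict. We write $\Delta c=\sum c'\otimes c''$, and $\epsilon$ for the counit. The generator of $C_0$ and all its degeneracies are denoted $e$. The cobar generator corresponding to $c$ is $\{c\}$.

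### Proof of Theorem D(1)

A homotopy equivalence of reduced Kan complexes induces an $\Omega$-quasi-isomorphism [RWZ2]. For the converse we use the fundamental bialgebra and universal cover introduced in [RWZ], in the following explicit form.

**The fundamental bialgebra.** Let $C$ be connected and degreewise torsion-free, and put $\pi(C)=H_0(\Omega NC)$. Define $t:C_1\to\pi(C)$ by $t(c)=\epsilon(c)+\{c\}$. The formula for the cobar differential shows that $\pi(C)$ is the ring generated by the linear map $t$, subject to
$$t(e)=1,\qquad t(d_1y)=\sum t(d_2y')\,t(d_0y'')\quad(y\in C_2).\tag{7}$$
By cocommutativity, the rule $t(c)\mapsto\sum t(c')\otimes t(c'')$ respects these relations. It makes $\pi(C)$ a bialgebra, naturally in $C$, and makes $t$ a coalgebra map. For a reduced Kan complex $X$, we get the group bialgebra $\pi(\mathbb ZX)=\mathbb Z[\pi_1X]$.

Suppose we are given a zigzag as in the theorem, and put $\Gamma=\pi_1X$. The zigzag identifies every $\pi(C)$ occurring in it with $\mathbb Z[\Gamma]$, compatibly with its maps. Taking grouplike elements identifies $\pi_1Y$ with $\Gamma$.

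**The universal cover.** Put $\tilde C_n=C_n\otimes\mathbb Z[\Gamma]$, with the tensor product coalgebra structure. The degeneracies and the faces $d_i$ with $i<n$ act on $C_n$ alone. The last face is
$$d_n(c\otimes g)=\sum d_nc'\otimes t(\ell c'')\,g,$$
where $\ell:C_n\to C_1$ is restriction to the last edge.

These are coalgebra maps, because $\otimes$ is the product of cocommutative coalgebras. To check the simplicial identities, apply $\mathrm{Hom}(B,-)$ for an arbitrary cocommutative coalgebra $B$. By (7), $t$ becomes a 1-cocycle on the simplicial set $\mathrm{Hom}(B,C)$ with values in the group $\mathrm{Hom}(B,\mathbb Z[\Gamma])$. Our formulas become those of the associated covering.

The group $\Gamma$ acts on $\tilde C$ by right multiplication. For $C=\mathbb ZX$ we get $\mathbb Z\tilde X$, where $\tilde X$ is the universal cover with its deck action. The same holds for $Y$.

**Invariance.** The normalized complex of $\tilde C$ is $NC\otimes\mathbb Z[\Gamma]$, with differential
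$$c\otimes g\longmapsto\partial c\otimes g+(-1)^n\sum d_nc'\otimes\{\ell c''\}g\qquad(c\in N_nC).$$
This is Brown's twisted tensor product $NC\otimes_\tau\mathbb Z[\Gamma]$, for the universal twisting cochain $\tau(c)=-\{c\}$.

The one-sided cobar construction $NC\otimes_\tau\Omega NC$ is a resolution of $\mathbb Z$ as a right $\Omega NC$-module. It is filtered by degree in $NC$, with quotients $N_iC\otimes\Omega NC$, and each $N_iC$ is flat over $\mathbb Z$. So it computes derived tensor products, and
$$N\tilde C\simeq\mathbb Z\otimes^{L}_{\Omega NC}\mathbb Z[\Gamma]$$
(see also [RWZ, §2.4]). Each map in the zigzag therefore induces a $\Gamma$-equivariant quasi-isomorphism of universal covers.

**Conclusion.** Torsion-free abelian groups form a full symmetric monoidal subcategory of the derived category of $\mathbb Z$. So $\tilde C$ is a simplicial $E_\infty$-coalgebra with $\Gamma$-action. Its geometric realization has underlying complex $N\tilde C$. For $C=\mathbb ZX$ the realization is $\mathbb Z[\tilde X]$, since $\mathbb Z[-]$ preserves colimits.

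We conclude that $\mathbb Z[\tilde X]\simeq\mathbb Z[\tilde Y]$ as coalgebras with $\Gamma$-action. The spaces $\tilde X$ and $\tilde Y$ are simply connected. By Corollary B(1), they are equivalent as spaces with $\Gamma$-action. Taking homotopy orbits gives $X\simeq Y$. ∎

### Proof of Theorem D(2)

Rector [Re] showed that there are uncountably many homotopy types of connected spaces $X$ with $\Omega X\simeq S^3$. We construct one coalgebra $D$ that receives an $\Omega$-quasi-isomorphism from the chains of each.

**Construction.** Use the standard simplicial abelian groups $K(A,n)$, and put $K=K(\mathbb Q,4)$. Let $J$ be the kernel of the counit of the simplicial coalgebra $\mathbb QK$. Define a linear map
$$J\to K\to K(\mathbb Q/\mathbb Z,4),$$
where the first map is the $\mathbb Q$-linear map $[x]-[0]\mapsto x$ and the second is reduction modulo $\mathbb Z$.

Let $W$ be the simplicial abelian group whose normalized complex is $\mathrm{id}:\mathbb Q/\mathbb Z\to\mathbb Q/\mathbb Z$ in degrees 4 and 3. Put $I=J\times_{K(\mathbb Q/\mathbb Z,4)}W$. There is an exact sequence
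$$0\to K(\mathbb Q/\mathbb Z,3)\to I\to J\to0.$$
Each $I_n$ is divisible, and the kernel of $I_n\to J_n$ is torsion. The tensor product of a torsion group and a divisible group is zero. Hence $I_n^{\otimes m}\cong J_n^{\otimes m}$ for all $m\ge2$.

Define a reduced comultiplication on $I$ by
$$I_n\to J_n\xrightarrow{\bar\Delta}J_n\otimes J_n\cong I_n\otimes I_n.$$
It is coassociative and cocommutative, because these identities can be checked in $J_n^{\otimes3}$ and $J_n^{\otimes2}$. So $D=\mathbb Ze\oplus I$ is a connected simplicial cocommutative coalgebra.

**Its cobar construction.** Write $\bar\Omega$ for the augmentation ideal of the cobar construction. The same divisibility argument shows that $\bar\Omega ND\to\bar\Omega N(\mathbb QK)$ is an isomorphism on words of length at least two. We therefore have an exact sequence of complexes
$$0\to\Sigma^2\,\mathbb Q/\mathbb Z\to\bar\Omega ND\to\bar\Omega N(\mathbb QK)\to0.$$

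By Adams' cobar theorem, the right-hand complex has homology $\tilde H_*(K(\mathbb Q,3);\mathbb Q)$. This is a single copy of $\mathbb Q=H_4(K;\mathbb Q)$, in degree 3. By construction of $I$, the connecting map $\mathbb Q\to\mathbb Q/\mathbb Z$ is the quotient map, up to sign. So the homology of $\bar\Omega ND$ is the subgroup $\mathbb Z\subset\mathbb Q$, in degree 3.

**The maps.** Let $X$ be a Kan complex with trivial 3-skeleton and $\Omega X\simeq S^3$. Choose $g:X\to K(\mathbb Z,4)\subset K$ representing a generator of $H^4(X;\mathbb Z)$. Since $g$ has integral values, the formula
$$x\longmapsto e+([gx]-[0],\,0)$$
defines a map of simplicial coalgebras $\mathbb ZX\to D$.

By Adams' theorem, the homology of $\bar\Omega N(\mathbb ZX)$ is $\tilde H_*(S^3)$, namely $H_4(X)$ placed in degree 3. The map $g$ carries this group isomorphically onto $\mathbb Z\subset H_4(K;\mathbb Q)$. Hence $\mathbb ZX\to D$ is an $\Omega$-quasi-isomorphism. ∎

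## References

- [BB] T. Bachmann, R. Burklund, *$E_\infty$-coalgebras and $p$-adic homotopy theory*, arXiv:2402.15850.
- [BH] J. Blomquist, J. Harper, *Integral chains and Bousfield–Kan completion*, Homology Homotopy Appl. 21 (2019).
- [EM] S. Eilenberg, J. C. Moore, *Homology and fibrations I*, Comment. Math. Helv. 40 (1966).
- [HA] J. Lurie, *Higher Algebra*, 2017.
- [He] G. Heuts, *Goodwillie approximations to higher categories*, Mem. Amer. Math. Soc. 272 (2021).
- [Ho] G. Horel, *Binomial rings and homotopy theory*, J. Reine Angew. Math. 813 (2024).
- [HS] K. Hess, B. Shipley, *The homotopy theory of coalgebras over a comonad*, Proc. London Math. Soc. 108 (2014).
- [M1] M. Mandell, *$E_\infty$ algebras and $p$-adic homotopy theory*, Topology 40 (2001).
- [M2] M. Mandell, *Cochains and homotopy type*, Publ. Math. IHÉS 103 (2006).
- [MP] J. P. May, K. Ponto, *More Concise Algebraic Topology*, University of Chicago Press, 2012.
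- [N] T. Nikolaus, *The generalized Segal conjecture and the coalgebraic Frobenius*, arXiv:2611.33372.
- [Re] D. Rector, *Loop structures on the homotopy type of $S^3$*, Lecture Notes in Math. 249 (1971).
- [Ri] F. Riedel, *On the deformation theory of $E_\infty$-coalgebras*, arXiv:2303.12958.
- [RWZ] M. Rivera, F. Wierstra, M. Zeinalian, *The simplicial coalgebra of chains determines homotopy types rationally and one prime at a time*, Trans. Amer. Math. Soc. 375 (2022), 3267–3303.
- [RWZ2] M. Rivera, F. Wierstra, M. Zeinalian, *The functor of singular chains detects weak homotopy equivalences*, arXiv:1808.10237.
- [St] M. Stelzer, *Pointed integral coalgebras and $R$-local homotopy theory*, arXiv:2604.00713.
- [Y] A. Yuan, *Integral models for spaces via the higher Frobenius*, J. Amer. Math. Soc. 36 (2023).
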